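\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Kb}{\overline K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fL}{\mathfrak L}
\newcommand{\bb}{\mathbf b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Zagier-Hoffman's conjectures in arbitrary genus]{Zagier-Hoffman's conjectures in positive characteristic for curves of arbitrary genus}
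\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 11M32; Secondary 11G09, 11J93, 11M38, 11R58}
\keywords{(Alternating) multiple zeta values, global function fields, Lang cover, Mahler's method}

\begin{document}

\begin{abstract}
Let $A$ be the ring of functions on a curve over $\Fq$ that are regular away from a rational point. For $A=\Fq[\theta]$, Im, Kim, Le, Ngo Dac and Pham found the dimension and a basis of the span of alternating multiple zeta values of given weight. We treat every curve. We construct a basis, prove that the generating series of the dimensions over $\Kb$ is $(1-x^q)/P(x)$ for a computable polynomial $P$, and express $P(1)$ in terms of the ideal classes of $A$. We also prove an analogue of Brown's theorem in every genus.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Classical setting}

Zagier \cite{Zag94} conjectured that the dimensions of the $\mathbb Q$-spans of Euler's multiple zeta values (MZV's) of fixed weight have generating series $1/(1-x^2-x^3)$. Hoffman \cite{Hof97} proposed the values with entries in $\{2,3\}$ as a basis. The upper bound is a theorem of Terasoma \cite{Ter02} and Deligne-Goncharov \cite{DG05}, and Brown \cite{Bro12} showed that Hoffman's values span. The conjectures thus predict two kinds of finiteness: the dimensions obey a linear recurrence, and bounded entries suffice. We prove both over every global function field with a rational place.

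\subsection{Function field setting}

\subsubsection{Alternating multiple zeta values}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over the field $\Fq$ of characteristic $p$, and let $\infty\in X(\Fq)$. Let $K$ be its function field, $A\subset K$ the ring of functions regular away from $\infty$, and $h$ the class number of $A$. We write $K_\infty$ for the completion at $\infty$, $\mathbb C_\infty$ for a completed algebraic closure of $K_\infty$, and $\Kb$ for the algebraic closure of $K$ in $\mathbb C_\infty$. We put $\deg a=-\ord_\infty a$, fix a uniformizer at $\infty$, and call a function monic if its leading coefficient at $\infty$ is $1$.

Fix a subgroup $\mu\subset\overline{\mathbb F}_q^\times$ of finite order $N$ and put $K_\mu=K(\mu)$. For $s_i\geq1$ and $\eps_i\in\mu$ we consider
\[
\zeta_A\begin{pmatrix}\eps_1&\dots&\eps_r\\ s_1&\dots&s_r\end{pmatrix}
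=\sum\frac{\eps_1^{\deg a_1}\cdots\eps_r^{\deg a_r}}{a_1^{s_1}\cdots a_r^{s_r}},
\]
summed over monic $a_i\in A$ with $\deg a_1>\dots>\deg a_r$. We call it an alternating multiple zeta value (AMZV) of weight $s_1+\dots+s_r$. The case $N=1$ gives Thakur's MZV's \cite{Tha04}. For $A=\Fq[\theta]$ the signs were introduced by Harada \cite{Har21}. Let $\cZ_w$ be the $K_\mu$-span and $\overline\cZ_w$ the $\Kb$-span of the AMZV's of weight $w$. In weight $0$ the only value is $1$.

\subsubsection{Known results}

For $A=\Fq[\theta]$ one has
\begin{equation}\label{eq:genus0}
\sum_{w\geq0}(\dim_{K_\mu}\cZ_w)\,x^w=\frac{1-x^q}{1-N(x+\dots+x^{q-1})-x^q}.
\end{equation}
For $N=1$ this was conjectured by Todd \cite{Tod18}, and Ngo Dac \cite{ND21} proved the upper bound. The cases $N=1$ and $N=q-1$, with explicit bases, are the main theorems of Im, Kim, Le, Ngo Dac and Pham \cite{IKLNDP}. Chang, Chen and Mishiba \cite{CCM23} independently settled $N=1$, and general $N$ is treated in \cite{IKLNDP2}. Later refinements, again for $\Fq[\theta]$, concern $\Fq$-linear relations \cite{IKN26,HHLL26} and the algebra structure \cite{Lai26}.

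In positive genus, Thakur \cite{Tha10} showed that the MZV's span an algebra. Lara Rodr\'iguez and Thakur \cite{LRT21} found zeta-like MZV's for rings of class number one, and Chung, Ngo Dac and Pellarin \cite{CNP23} constructed Eulerian families for general $A$. We know of no published determination of the dimensions when $g>0$.

\subsection{Main results}

\subsubsection{Statements of the main results}

For an ideal class $C$ of $A$, let $d(C)\in\{0,\dots,g\}$ be the least degree of an ideal of $A$ in $C$. We put
\[ \kappa=\sum_{C}q^{\,g-d(C)}. \]
Thus $\kappa=1$ if $g=0$, and $\kappa=q+h-1$ if $g=1$. Our first result is the analogue of Zagier's conjecture.

\begin{theoremx}\label{thm:A}
For every $(X,\infty)$ and every $\mu$ there are polynomials $P,R\in\mathbb Z[x]$ with constant term $1$ such that
\[
\sum_{w\geq0}(\dim_{\Kb}\overline\cZ_w)\,x^w=\frac{1-x^q}{P(x)},\qquad
\sum_{w\geq0}(\dim_{K_\mu}\cZ_w)\,x^w=\frac{(1-x^q)R(x^{q-1})}{P(x)},
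\]
and
\[ P(1)=-N(q-1)\kappa,\qquad R(1)=h. \]
They can be computed from $(X,\infty,\mu)$ by a finite algorithm. Both sequences of dimensions are asymptotic to positive multiples of $\lambda^w$, where $\lambda$ is an algebraic integer with $1<\lambda<N+1$.
\end{theoremx}

There are $N(N+1)^{w-1}$ AMZV's of weight $w\geq1$. So on every curve the dimension is an exponentially small fraction of their number.

For sequences $Q_1,\dots,Q_r$ in $\mathbb C_\infty$ tending to $0$ we put
\[ \Li(Q_1,\dots,Q_r)=\sum_{d_1>\dots>d_r\geq0}Q_1(d_1)\cdots Q_r(d_r). \]
In \S\ref{sec:letters} we construct, by linear algebra in spaces of dimension $O(s)$, finite sets $\cB_s$ of $K_\mu$-valued sequences for $s\geq1$. We put $n_s=|\cB_s|$.

\begin{theoremx}\label{thm:B}
The sum of the spaces $\overline\cZ_w$ is direct. The numbers
\[ \zeta_A(q-1)^j\Li(Q_1,\dots,Q_r),\qquad j,r\geq0,\quad Q_i\in\cB_{s_i},\quad (q-1)j+\textstyle\sum s_i=w, \]
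form a basis of $\overline\cZ_w$. Further, $n_s=N\kappa s/q+O(1)$ and
\begin{equation}\label{eq:P}
P(x)=(1-x^{q-1})(1-x^q)\Big(1-\sum_{s\geq1}n_sx^s\Big).
\end{equation}
\end{theoremx}

The proof expands any AMZV in this basis, so it determines all linear relations. Our last result is an analogue of Brown's theorem. Let $S_d(s)$ be the sum of $a^{-s}$ over the monic $a\in A$ of degree $d$.

\begin{theoremx}\label{thm:C}
There is an integer $n$, independent of $w$, such that $\cZ_w$ is spanned by the sums
\[ \sum_{d_1\geq\dots\geq d_r\geq0}\ \prod_{i=1}^r\eps_i^{d_i}S_{d_i}(1)^{s_i},\qquad \eps_i\in\mu,\quad 1\leq s_i\leq n,\quad \textstyle\sum s_i=w. \]
\end{theoremx}

For $g=0$ we recover \eqref{eq:genus0} in \S\ref{sec:genus0}. For $g>0$ we do not obtain a closed formula for all the coefficients of $P$, nor an a priori bound for its degree. As in \cite[Theorem A]{IKLNDP}, the basis consists of sums of polylogarithmic type rather than of individual AMZV's.

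\subsubsection{Ingredients of the proofs}

Thakur \cite{Tha92} and Anderson \cite{And94} discovered that power sums are interpolated by algebraic functions along an orbit of Frobenius. We prove the version we need, on the curve $Y$ of the Hilbert class field. We then replace $S_d(s)$ by $S_d(1)^s$, as is done in genus zero in \cite{IKLNDP,CCM23,IKN26}. Summands that are exact differences are removed by summation by parts, a discrete form of Chen's reduction of iterated integrals \cite{Che77}. For the transcendental part we use Mahler's method, which was brought to this subject by Denis, in the form proved by Fernandes \cite{Fer18}.

The main new ingredient is a finiteness theorem. The summands, and the sequences whose differences are summands, lie in the section rings of two explicit $\mathbb Q$-divisors on $Y$. We show that they form finitely generated modules of bounded codimension in each weight. The dimensions are then governed by the difference of two Hilbert series.

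\subsubsection{Plan of the paper}
\begin{itemize}
\item In \S\ref{sec:geometry} we realize power sums as sections of line bundles on $Y$.
\item In \S\ref{sec:algebraic} we show that the values in Theorem \ref{thm:B} span.
\item In \S\ref{sec:transcendental} we show that they are linearly independent.
\item In \S\ref{sec:applications} we prove the finiteness theorem and deduce the main results.
\end{itemize}

\section{Power sums and the Lang cover}\label{sec:geometry}

\subsection{Power sums}

Let $\fa$ run through nonzero ideals of $A$ representing the ideal classes, with $A$ among them. We also view $\fa$ as a divisor. For $d\in\mathbb Z$ we put
\[ E_d=(d-1+\deg\fa)\infty-\fa,\qquad \Lambda_d=H^0(X,E_d)=\{a\in\fa:\deg a<d+\deg\fa\}. \]
Then $\dim\Lambda_d=d-g$ for $d\geq2g$. The largest $d$ with $\Lambda_d=0$ is $d_\fa:=d([\fa]^{-1})$.

Let $u_\fa(d)$ be the sum of $1/a$ over the monic $a\in\Lambda_{d+1}\setminus\Lambda_d$, and put
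\[ e_{\fa,d}(x)=x\prod_{0\neq a\in\Lambda_d}(1-x/a)=\sum_{k\geq0}\alpha_{k,\fa}(d)\,x^{q^k}. \]
We write $\Fq$-linear series as twisted series in $\tau:x\mapsto x^q$. Since $\sum_{b\in\Lambda_d}(x+b)^{-1}=1/e_{\fa,d}(x)$, we have $u_\fa(d)=1/e_{\fa,d}(a)$ for any monic $a\in\Lambda_{d+1}\setminus\Lambda_d$. Hence
\begin{gather}
e_{\fa,d+1}=(1-u_\fa(d)^{q-1}\tau)\,e_{\fa,d},\label{eq:rec}\\
\sum_{s\geq1}S_d(s)x^{s-1}=\frac{u_A(d)}{1-u_A(d)\,e_{A,d}(x)}.\label{eq:goss}
\end{gather}
Both formulas also hold when $\Lambda_{d+1}=\Lambda_d$. If $a\in A$ is monic of degree $n$ and $d\geq2g$, then $a\Lambda_d$ has codimension $n$ in $\Lambda_{d+n}$. Therefore
\begin{equation}\label{eq:mult}
e_{\fa,d+n}\,a\,e_{\fa,d}^{-1}\ \text{ has degree $n$ in $\tau$ and sends $1/u_\fa(d)$ to $1/u_\fa(d+n)$.}
\end{equation}

Finally, let $\Lambda$ be any nonzero $\Fq$-subspace of $\fa$. The coefficient of $x^q$ in $x\prod_{0\neq a\in\Lambda}(1-x/a)$ is
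\begin{equation}\label{eq:nonzero}
-\sum_{a\in\Lambda\text{ monic}}a^{1-q}\neq0,
\end{equation}
because $\Lambda$ has a unique monic element of least degree.

\subsection{The Lang cover}

Let $\xi\in X(\Kb)$ be the generic point. For points, divisors and functions on $X_{\Kb}$, the superscript $(i)$ means raising coordinates or coefficients to the power $q^i$. Thus $a(\xi^{(i)})=a^{q^i}$ for $a\in K$. Let $J$ be the Jacobian of $X$ and put
\[ Y=\{(Z,z)\in J\times X:\ Z^{(1)}-Z=[\infty-z]\}. \]
The projection $\nu:Y\to X$ is \'etale and Galois with group $J(\Fq)$, and $Y$ is geometrically connected \cite[Ch.~VI]{Ser88}. The points above $\infty$ are the rational points $\infty_\fa=(c_\fa,\infty)$, where $c_\fa=[(\deg\fa)\infty-\fa]$. By Hensel's lemma $\xi$ lifts to a point $(W,\xi)\in Y(K_\infty)$ that reduces to $\infty_A$. Its field of definition $H\cong\Fq(Y)$ has degree $h$ over $K$.

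From now on $Y$ is viewed over $\Kb$. Let $\cF$ be its function field and $\varphi$ its $\Kb$-linear Frobenius endomorphism. On points $\varphi(y)=y^{(1)}$, and on functions $\varphi(\cF)=\cF^q$. The points above the $\xi^{(i)}$, $i\in\mathbb Z$, will be called \emph{special}. They are
\[ y_{\fa,d}=(c_\fa+W^{(d-g+1)},\,\xi^{(d-g+1)}),\qquad d\in\mathbb Z. \]
We have $\varphi(y_{\fa,d})=y_{\fa,d+1}$, and $y_{\fa,d}\to\infty_\fa$ in $Y(\mathbb C_\infty)$ as $d\to+\infty$.

Let $\cN$ be the line bundle on $X\times Y$, trivialized along $\infty\times Y$, whose restriction $\cN_y$ at $y=(Z,z)$ has class $g\infty+Z-W^{(1)}$. For $y=y_{\fa,d}$ this is the class of
\begin{equation}\label{eq:class}
\begin{cases}
E_{d+1}-\xi^{(1)}-\dots-\xi^{(d-g)}&\text{if }d\geq g,\\
E_{d+1}+\xi+\xi^{(-1)}+\dots+\xi^{(d-g+1)}&\text{if }d<g.
\end{cases}
\end{equation}
Let $\Gamma\subset X\times Y$ be the graph of $\nu$. The seesaw principle gives an isomorphism
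\begin{equation}\label{eq:seesaw}
(1\times\varphi)^*\cN\cong\cN(\infty\times Y-\Gamma+X\times\nu^*\infty).
\end{equation}
We normalize it to respect the trivializations along $\infty\times Y$, using the fixed uniformizer.

Put $\cL=(\cN|_{\xi\times Y})^{-1}$. Then $\varphi^*\cL\cong\cL(\nu^*\xi-\nu^*\infty)$, and in particular $\deg\cL=0$. Let $\cR_s$ be the space of rational sections of $\cL^{\otimes s}$, whose elements we say have weight $s$. We obtain an endomorphism $\varphi$ of the graded $\Kb$-algebra $\cR=\bigoplus_{s\geq0}\cR_s$. For $F\in\cR_s$ it satisfies
\begin{equation}\label{eq:ord}
\ord_y(\varphi F)=q\ord_{\varphi(y)}F+
\begin{cases}
s&\text{if }\nu(y)=\infty,\\ -s&\text{if }\nu(y)=\xi,\\ 0&\text{otherwise.}
\end{cases}
\end{equation}

For $y=y_{\fa,d}$ with $d\geq g$, we identify $\cN_y$ with the sheaf of the divisor \eqref{eq:class} so that the trivialization at $\infty$ becomes the leading coefficient. This identification is unique, so \eqref{eq:seesaw} becomes the identity. The function $1$ is then a basis of the fibre at $\xi$. Hence each $F\in\cR_s$ regular at $y_{\fa,d}$ has a value $F_\fa(d)\in\Kb$, and
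\[ (\varphi F)_\fa(d)=F_\fa(d+1). \]
The values for large $d$ determine $F$.

\subsection{Power sums as sections}

We use Moore's determinant in the following form. Let $E$ be a divisor defined over $\Fq$. If $h^1(E)=0$, then subtracting $h^0(E)$ consecutive twists of $\xi$ from $E$ gives a divisor without cohomology. By Serre duality, if $h^0(E)=0$, the same holds after adding $h^1(E)$ consecutive twists.

\begin{proposition}\label{prop:sections}
There exist $u\in\cR_1$ and $\alpha_k\in\cR_{q^k-1}$ such that, for every $\fa$, the value of $u$ at $y_{\fa,d}$ is $u_\fa(d)$ for $d\geq2g$, and that of $\alpha_k$ is $\alpha_{k,\fa}(d)$ for large $d$. Further, $\ord_yu=0$ at every non-special point $y$.
\end{proposition}

\begin{proof}
On the open subset of $Y$ where $H^0(\cN_y(-\infty))=0$, the bundle $\cN_y$ has a unique section $\psi$ with value $1$ at $\infty$. We define $u^{-1}=\psi(\xi)$. This section of $\cL^{-1}$ is regular on that open set, and it vanishes there exactly when $H^0(\cN_y(-\xi))\neq0$.

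Let $y=y_{\fa,d}$ with $d\geq2g$. By Moore's determinant $y$ lies in the open set, and $\psi=\psi_d$ is the monic element of $\Lambda_{d+1}\otimes\Kb$ vanishing at $\xi^{(1)},\dots,\xi^{(d-g)}$. The linear form
\[ f\mapsto\sum_k\alpha_{k,\fa}(d)f(\xi^{(k)}) \]
kills $\Lambda_d\otimes\Kb$. So it takes the same value on $\psi_d$ and on a monic $a\in\Lambda_{d+1}\setminus\Lambda_d$. This gives $\psi_d(\xi)=e_{\fa,d}(a)=1/u_\fa(d)$.

Now let $k\geq1$ and $d\geq2g+k$. Then $\psi'=\psi_{d-k}^{(k)}$ is the monic generator of $H^0(\cN_y(\xi^{(1)}+\dots+\xi^{(k)}-k\infty))$. Let $\psi''$ generate $H^0(\cN_y(\xi^{(k)}-\infty))$. The same linear form gives $\alpha_{k,\fa}(d)=-\psi''(\xi)/\psi''(\xi^{(k)})$, that is,
\[
\alpha_{k,\fa}(d)=-\frac{\psi''}{\psi}(\xi)\cdot\frac{\psi'}{\psi''}(\xi^{(k)})\cdot\frac{u_\fa(d-k)^{q^k}}{u_\fa(d)}.
\]
The three spaces of sections form line bundles over a dense open subset of $Y$. So the product of the first two factors is the value at $y$ of an element of $\cF$ independent of $\fa$. Since $(u/\varphi^ku)^{q^k}\in\varphi^k(\cF)$, we have $u^{q^k}=\varphi^kF$ for some $F\in\cR_{q^k}$. The last factor is the value of $F/u$. This constructs $\alpha_k$.

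The final claim is Drinfeld's vanishing lemma \cite{Mum78}, whose proof we recall. Let $y=(Z,z)$ be non-special, and let $D$ represent $\cN_y(-\infty)$ or $\cN_y(-\xi)$. Then $D^{(1)}=D+\eta-z+\dv f$ for some function $f$, with $\eta=\xi^{(1)}$ or $\eta=\xi$ respectively. Define $D_k$ for $k\in\mathbb Z$ by $D_0=D$ and $D_{k+1}=D_k+\eta^{(k)}$. As $z$ is not a twist of $\eta$, the map $\psi\mapsto f\psi^{(1)}$ sends $H^0(D_k)\setminus H^0(D_{k-1})$ into $H^0(D_{k+1})\setminus H^0(D_k)$. If $H^0(D)\neq0$, we get $h^0(D_k)\geq k+1$ for all $k\geq0$. This contradicts the Riemann-Roch theorem, since $\deg D=g-1$.
\end{proof}

Thus $\cR=\cF[u]$. We put $e=\sum\alpha_k\tau^k$. The identities \eqref{eq:rec} and \eqref{eq:mult} hold for $e$ and $u$, with $\varphi$ in place of the shift $d\mapsto d+1$. In particular,
\begin{equation}\label{eq:alpha}
\varphi\alpha_k-\alpha_k=-u^{q-1}\alpha_{k-1}^q,\qquad\alpha_0=1.
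\end{equation}

\subsection{Behaviour at the special points}

Fix $\fa$. Let $\Omega$ be a completed algebraic closure of the completion of $\cF$ at $y_{\fa,g}$. We normalize its valuation by $v=q\ord_{y_{\fa,g}}$. The residue field is $\Kb$, and we denote reduction by a bar.

Choose $b\in\cR_1$ with $b_\fa(g)=1$. The map $\varphi$ extends to an automorphism of $\cF^{\mathrm{perf}}[u]$, so for $F\in\cR_s$ and all $d\in\mathbb Z$ we can put $F_d=(\varphi^{d-g}F)/b^s\in\Omega$. Then $(\varphi F)_d=F_{d+1}$, and \eqref{eq:ord} gives
\begin{equation}\label{eq:v}
v(F_d)=q^{d-g+1}\ord_{y_{\fa,d}}F+\begin{cases}s&\text{if }d<g,\\0&\text{if }d\geq g.\end{cases}
\end{equation}
We have $\overline{F_d}=F_\fa(d)$ whenever the right side is defined. For $F\neq0$ we have $v(F_d)=s$ for $d\ll0$ and $v(F_d)=0$ for $d\gg0$. Consequently,
\begin{equation}\label{eq:eigen}
\varphi\text{ has no eigenvector in }\cR_s\text{ for }s>0.
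\end{equation}

\begin{proposition}\label{prop:special}
\begin{enumerate}
\item We have $v(u_d)=1$ for $d<d_\fa$, $v(u_d)=0$ for $d=d_\fa$, and $v(u_d)\geq0$ for $d>d_\fa$.
\item For $d\geq d_\fa$ the series $e_d$ has integral coefficients and $\bar e_d$ is a polynomial. For $d>d_\fa$ we have $v(\alpha_{1,d})=0$.
\item If $\fa=A$, then $\bar u_d=u_A(d)$ and $\bar e_d=e_{A,d}$ for all $d\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $y=y_{\fa,d}$. By \eqref{eq:class} and Moore's determinant, $\cN_y(-\infty)$ has no nonzero section for $d\leq d_\fa$, and $\cN_y(-\xi)$ has none for $d<d_\fa$. If $d=d_\fa<g$, then $H^0(\cN_y(-\xi))\supset\Lambda_{d+1}\neq0$. By \eqref{eq:v} we get
\[ v(u_d)=1\quad(d<d_\fa),\qquad v(u_{d_\fa})<1. \]

We now use \eqref{eq:alpha} and induction on $k$. Moving upwards from $d\ll0$, we find $v(\alpha_{k,d})\geq q^k-1$ for $d\leq d_\fa$. Moving downwards from $d\gg0$, we find that $e_d$ is integral and $\bar e_d=e_{\fa,d}$ for all $d\geq2g$.

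\textbf{Step 2.} By Step 1, $e_{d_\fa}$ is an isometric bijection of the disc $\{x\in\Omega:v(x)>-1\}$. By \eqref{eq:rec}, every $e_d$ with $d\geq d_\fa$ converges on this disc. The kernels $V_d$ increase with $d$, and $\dim_{\Fq}V_d\leq d-d_\fa$. By \eqref{eq:mult} we have $aV_d\subset V_{d+\deg a}$, so $V=\bigcup V_d$ is an $A$-module.

Let $V^0=\{x\in V:v(x)\geq0\}$. For $d\geq2g$, Hensel's lemma shows that reduction maps $V_d\cap V^0$ bijectively onto $\Lambda_d$, which has dimension $d-g$. Hence $V/V^0$ is finite. It is also a torsion-free $A$-module, because $v$ is trivial on $A\subset\Kb$. Therefore $V=V^0$. So every nonzero element of $V$ has valuation $0$, and reduction is an $A$-linear bijection $V\to\fa$.

\textbf{Step 3.} The space $V_{d_\fa+1}$ contains an element of valuation $-v(u_{d_\fa})$, so $v(u_{d_\fa})=0$. Suppose that $e_d$ is integral and $v(u_d)<0$. Then $1/u_d=e_d(x)$ for some $x\neq0$ with $v(x)>0$. This $x$ lies in $V_{d+1}$, which is impossible.

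By induction $u_d$ and $e_d$ are integral for all $d\geq d_\fa$, and $\bar e_d$ is a polynomial with kernel $\overline{V_d}\subset\fa$. This kernel is nonzero for $d>d_\fa$. Together with \eqref{eq:nonzero}, this proves (1) and (2).

\textbf{Step 4.} Let $\fa=A$, so that $d_\fa=0$. Taking $a$ of large degree $n$, we get $a\overline{V_d}\subset\overline{V_{d+n}}=\Lambda_{d+n}$, whence $\overline{V_d}\subset\Lambda_d$. In particular $\overline{V_1}=\Fq$. Then $a\in\overline{V_{1+\deg a}}$ for every nonzero $a\in A$. So $\overline{V_d}=\Lambda_d$ and $\bar e_d=e_{A,d}$.

By \eqref{eq:rec}, $\bar u_d^{\,q-1}=u_A(d)^{q-1}$. If this is nonzero, write $1/\bar u_d=e_{A,d}(a')$ with $a'\in A$ of degree $d$. For monic $a$ of large degree $n$, the reduction of \eqref{eq:mult} gives $1/u_A(d+n)=e_{A,d+n}(aa')$. Thus $a'$ is monic and $\bar u_d=u_A(d)$.
\end{proof}

\subsection{Two section rings}

We introduce the $\mathbb Q$-divisors
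\[
D^1=\frac{\nu^*\infty}{q-1}+\sum_\fa\sum_{d=d_\fa}^{g-1}q^{g-1-d}\,y_{\fa,d},\qquad
D^0=D^1-\sum_\fa q^{g-1-d_\fa}\,y_{\fa,d_\fa}.
\]
Their degrees are $\kappa/(q-1)$ and $\kappa/(q(q-1))$. For $F\in\cR_s$ and $i\in\{0,1\}$, let $o^i_y(F)$ be the coefficient of $y$ in $\dv F+sD^i$. At a special point $y=y_{\fa,d}$, this equals $q^{g-1-d}(v(F_d)-s)$ if $d\leq d_\fa-i$, and $q^{g-1-d}v(F_d)$ otherwise. Together with \eqref{eq:ord}, this gives
\begin{equation}\label{eq:o}
o^1_y(\varphi F)=q\,o^0_{\varphi(y)}(F),\qquad o^1_y(F)\geq o^0_y(F)
\end{equation}
for all $y$. The inequality is an equality unless $y=y_{\fa,d_\fa}$, where the difference is $sq^{g-1-d_\fa}$.

Let $\cR^i\subset\cR$ be the graded subring defined by $o^i_y\geq0$ for all $y$. We say that $F\in\cR^i_s$ vanishes at $y$ if $o^i_y(F)>0$. As the section ring of an ample $\mathbb Q$-divisor, $\cR^i$ has two standard properties:
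\begin{itemize}
\item $\dim\cR^i_s=s\deg D^i+O(1)$;
\item $\cR^i$ is finite over any subalgebra generated by homogeneous elements of positive weight without common zero.
\end{itemize}

\begin{lemma}\label{lem:closed}
Let $F\in\cR_s$ and $\eps\in\mu$. If $\eps\varphi F-F\in\cR^1$, then $F\in\cR^0$.
\end{lemma}

\begin{proof}
Otherwise $o^0(F)$ attains a negative minimum at some point $\varphi(y)$. By \eqref{eq:o}, $o^1_y(\varphi F)$ is negative and smaller than $o^1_y(F)$. This contradicts the hypothesis.
\end{proof}

We have $u\in\cR^1$ by Propositions \ref{prop:sections} and \ref{prop:special}. Then $\alpha_k\in\cR^0$ by \eqref{eq:alpha} and Lemma \ref{lem:closed}. We put $\cC=\Kb[u,\alpha_1,\alpha_2,\dots]\subset\cR^1$.

\begin{proposition}\label{prop:birational}
\begin{enumerate}
\item At each $\infty_\fa$ the section $\alpha_1$ does not vanish, $\varphi\alpha_1/\alpha_1$ has value $1$, and $u^{q-1}/\alpha_1$ is a uniformizer.
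\item The ring $\cR^1$ is finite over $\Kb[u,\alpha_1]$.
\item The rings $\cC$ and $\cR$ have the same fraction field. There is a nonzero homogeneous $\gamma\in\cR^1$ with $\gamma\cR^1\subset u\cC$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:nonzero} the sequence $\alpha_{1,\fa}(d)$ has a nonzero limit. So $\varphi\alpha_1/\alpha_1$ has value $1$ at $\infty_\fa$. Now \eqref{eq:ord} gives $\ord_{\infty_\fa}\alpha_1=-1$, which proves (1).

In $\cR^1$ the section $u$ can vanish only at the $\infty_\fa$ and at the $y_{\fa,d}$ with $d>d_\fa$. The section $\alpha_1$ vanishes at none of these points, so (2) follows.

Let $\cF_0\subset\cF$ be generated over $\Kb$ by $u^{q-1}/\alpha_1$ and the functions
\[ j_k=\alpha_k/\alpha_1^{(q^k-1)/(q-1)}. \]
The values $j_k(\infty_\fa)$ are the coefficients of the exponential function of a lattice homothetic to $\fa$. So they determine the class of $\fa$, and infinitely many of them are nonzero.

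Suppose that $y$ and $\infty_A$ induce the same place of $\cF_0$. Then $u$ vanishes at $y$. The point $y$ is not special, since otherwise $j_k(y)=0$ for large $k$ by Proposition \ref{prop:special}(2). Hence $y=\infty_\fa$ for some $\fa$, and $\fa=A$. By (1) this point is unramified over $\cF_0$, so $\cF_0=\cF$. It follows that $\cR^1/\cC$ is a finitely generated graded torsion $\cC$-module, which gives $\gamma$.
\end{proof}

\section{Generators for the span of AMZV's}\label{sec:algebraic}

\subsection{Letters}\label{sec:letters}

We now take $\fa=A$. For homogeneous $F\in\cR^1$ and $d\geq0$ we write $F(d)=\overline{F_d}$. By Proposition \ref{prop:special}(3), $u(d)=S_d(1)$ and $\alpha_k(d)=\alpha_{k,A}(d)$ for all $d\geq0$.

Let $\cR[\mu]=\bigoplus_{\eps\in\mu}[\eps]\cR$ be the group algebra. We put $\varphi[\eps]=\eps[\eps]$, $[\eps](d)=\eps^d$ and $\Delta=\varphi-1$. By \eqref{eq:eigen}, $\Delta$ is injective in positive weight. If $F\in\cR^0_s[\mu]$ with $s>0$, then $F(0)=0$, and so
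\begin{equation}\label{eq:telescope}
F(d)=\sum_{0\leq i<d}(\Delta F)(i).
\end{equation}

We put $\cE_0=\Kb$ and define recursively, for $s\geq1$,
\[
\cA_s=\sum_{j=1}^s\sum_{\eps\in\mu}[\eps]u^j\cE_{s-j},\qquad
\cE_s=\{F\in\cR_s[\mu]:\Delta F\in\cA_s\}.
\]
Elements of $\cA_s$ are called \emph{letters} of weight $s$. The spaces $\cA=\bigoplus\cA_s$ and $\cE=\bigoplus\cE_s$ are also graded by $\mu$. By Lemma \ref{lem:closed} we have $\cA\subset\cR^1[\mu]$ and $\cE\subset\cR^0[\mu]$.

Induction on the weight and the formula
\[ \Delta(FF')=F\Delta F'+F'\Delta F+\Delta F\,\Delta F' \]
show that $\cE$ is a ring. Hence $\cA$ is stable under multiplication by $\cA$, $\cE$ and $\varphi\cE$. By \eqref{eq:alpha} we have $\alpha_k\in\cE$, and therefore $u\cC[\mu]\subset\cA$.

These spaces are defined over $K_\mu$. Indeed, consider the $F\in\cR_s$ with $F_A(d)\in K$ for all large $d$. They span $\cR_s$ by Proposition \ref{prop:birational}(3), since denominators can be chosen in $K[u,\alpha_1,\dots]$. For such elements, linear independence over $K$ implies linear independence over $\Kb$. So they give a $\varphi$-stable $K$-structure on $\cR$, and hence $K_\mu$-structures on $\cA$ and $\cE$. We call the elements of these structures \emph{rational}.

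We let $\cB_s$ be a set of rational letters of the form $[\eps]Q$, $Q\in\cR_s$, that lifts a basis of $\cA_s/\Delta\cE_s$. Thus
\begin{equation}\label{eq:ns}
n_s=\dim\cA_s-\dim\cE_s.
\end{equation}
A word $\bb$ is a finite sequence of letters. Its depth is its length, and its weight $w(\bb)$ is the sum of the weights of its letters. We put $\cB=\bigcup\cB_s$.

\subsection{Limits}

By \eqref{eq:telescope} and induction on the weight, letters tend to $0$ and each $F\in\cE_s$ has a limit $F(\infty)$. For example, $\alpha_1(\infty)=-\zeta_A(q-1)$.

Suppose that $[\eps]F\in\cE_s$, with $F\in\cR_s$, has a nonzero limit. Then $F^{q-1}/\alpha_1^s$ is a unit at $\infty_A$, so $s=(q-1)j$ for an integer $j$. Convergence then forces $\eps=1$, and
\[ F(\infty)=(F/\alpha_1^j)(\infty_A)\cdot\alpha_1(\infty)^j. \]
We denote by $\Pi_j\subset\Kb\zeta_A(q-1)^j$ the $K_\mu$-space of limits of rational elements of $\cE_{(q-1)j}$. We have $\Pi_i\Pi_j\subset\Pi_{i+j}$.

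\begin{lemma}\label{lem:periods}
The sequence $\dim_{K_\mu}\Pi_j$ starts at $1$, is non-decreasing, and equals $h$ for large $j$.
\end{lemma}

\begin{proof}
The spaces $\Pi_j/\alpha_1(\infty)^j$ increase with $j$, and their union is a field $H'$ algebraic over $K_\mu$. For rational $F$ as above, $F/\alpha_1^j$ takes values in $K_\mu$ at infinitely many $H$-rational points $y_{A,d}$. So it is defined over $H(\mu)$, and $H'\subset H(\mu)$.

On the other hand, $H'$ contains the numbers $j_k(\infty_A)\in H$. These generate a field of definition of a rank one Drinfeld $A$-module. Any such field contains the Hilbert class field of $A$ \cite{Hay79}, which has degree $h$ over $K$. So they generate $H$, and $H'=H(\mu)$. Finally $[H(\mu):K_\mu]=h$, because $Y$ is geometrically connected.
\end{proof}

\subsection{Summation by parts}

We write $\Li_{<d}$ for the part of the sum $\Li$ where $d_1<d$, and we truncate AMZV's in the same way. Let $\cT_w$ be the $K_\mu$-span of the sequences
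\[ d\mapsto\Li_{<d}([\eps_1]u^{s_1},\dots,[\eps_r]u^{s_r}),\qquad \textstyle\sum s_i=w. \]
The stuffle product gives $\cT_w\cT_{w'}\subset\cT_{w+w'}$.

\begin{lemma}\label{lem:bridge}
The space $\cT_w$ contains $\Li_{<d}(\bb)$ for each word $\bb$ of weight $w$ in rational letters, and $F(d)$ for each rational $F\in\cE_w$. It is spanned by the truncated AMZV's of weight $w$.
\end{lemma}

\begin{proof}
For $w\geq1$ the space $\cT_w$ is spanned by the sums $\sum_{i<d}\eps^iu(i)^jT(i)$ with $j\geq1$ and $T\in\cT_{w-j}$. The first assertion follows by induction on $w$ from the definition of $\cA$ and \eqref{eq:telescope}.

By \eqref{eq:goss}, $S_d(j)-u(d)^j$ lies in $\sum_{0<i<j}u(d)^i\cT_{j-i}$. The second assertion follows by induction on $w$, and for fixed $w$ on $j$.
\end{proof}

In particular $\sum_w\cZ_w$ is a ring, and $\Pi_j\subset\cZ_{(q-1)j}$.

\begin{proposition}\label{prop:span}
We have $\cZ_w=\sum\Pi_j\Li(\bb)$, summed over $j\geq0$ and the words $\bb$ in $\cB$ with $(q-1)j+w(\bb)=w$.
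\end{proposition}

\begin{proof}
By Lemma \ref{lem:bridge} the right side lies in $\cZ_w$, and $\cZ_w$ is spanned by the values of $\Li$ on words of weight $w$ in rational letters. Let $F\in\cE_s$ with $s>0$. By \eqref{eq:telescope},
\begin{align*}
\Li(\dots,Q,\Delta F,Q',\dots)&=\Li(\dots,QF,Q',\dots)-\Li(\dots,Q,(\varphi F)Q',\dots),\\
\Li(\Delta F,Q',\dots)&=F(\infty)\Li(Q',\dots)-\Li((\varphi F)Q',\dots),\\
\Li(\dots,Q,\Delta F)&=\Li(\dots,QF),
\end{align*}
and $\Li(\Delta F)=F(\infty)$. Every entry on the right is a letter, and the depth has dropped. Each rational letter of weight $s$ is a $K_\mu$-combination of $\cB_s$ plus a term $\Delta F$ with $F$ rational. We conclude by induction on the depth.
\end{proof}

\section{Mahler series and linear independence}\label{sec:transcendental}

\subsection{A criterion for linear independence}

Let $\varphi$ act on $\Kb((t))$ by $f(t)\mapsto f(t^q)$. By a \emph{Mahler series} we mean a power series that converges near $0$, has coefficients in a finite extension of $K$, and whose iterates under $\varphi$ span a finite-dimensional space over $\Kb(t)$. We use the following analogue of Nishioka's theorem.

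\begin{theorem}[Fernandes \cite{Fer18}]\label{thm:Fernandes}
Let $\mathbf f$ be a vector of Mahler series with $\mathbf f(t^q)=M(t)\mathbf f(t)$, where $M$ is invertible over $\Kb(t)$. Let $\beta\in\Kb$ with $0<|\beta|_\infty<1$ lie in the disc of convergence. Suppose that no $\beta^{q^i}$, $i\geq0$, is a pole of $M$ or $M^{-1}$. Then
\[ \operatorname{trdeg}_{\Kb}\Kb(\mathbf f(\beta))=\operatorname{trdeg}_{\Kb(t)}\Kb(t)(\mathbf f). \]
\end{theorem}

Let $\cF'$ be the algebraic closure of $\Kb(t)$ in $\Kb((t))$. The next lemma is a variant of the argument with regular extensions in \cite{Fer19}.

\begin{lemma}\label{lem:specialization}
Let $f_1,\dots,f_m$ be Mahler series that are linearly independent over $\cF'$. Let $\beta\in\Kb$ with $0<|\beta|_\infty<1$. Then the numbers $f_i(\beta^{q^d})$ are linearly independent over $\Kb$ for all large $d$.
\end{lemma}

\begin{proof}
Complete the $f_i$ to a basis $\mathbf f$, consisting of Mahler series, of a $\varphi$-stable $\Kb(t)$-space. The associated matrix $M$ is invertible, because $\Kb(t)$ and $\Kb((t^q))$ are linearly disjoint over $\Kb(t^q)$. So Theorem \ref{thm:Fernandes} applies at $\beta^{q^d}$ for large $d$. Let $n$ be the transcendence degree occurring there.

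The extension $\Kb((t))/\cF'$ is regular, since $\cF'$ is algebraically closed in $\Kb((t))$ and $t$ is a $p$-basis of both fields. Hence $\cF'[\mathbf f]$ is geometrically integral of dimension $n$. Choose a monic Gr\"obner basis of its ideal of relations. This gives a model $B$ of $\cF'[\mathbf f]$ that is free over a finitely generated $\Kb$-algebra $S\subset\cF'$. After inverting a nonzero element of $S$, all closed fibres of $B$ are integral of dimension $n$ \cite[\S9]{EGA}, and $f_1,\dots,f_m$ stay linearly independent in each of them.

Algebraic series converge on a punctured disc around $0$. So for large $d$, evaluation at $\beta^{q^d}$ defines a homomorphism $S\to\Kb$ and a homomorphism from the corresponding fibre of $B$ to $\mathbb C_\infty$. The image of the latter has transcendence degree $n$, so it is injective.
\end{proof}

\subsection{Series attached to words}

Let $z\in K$ be a uniformizer at $\infty$, viewed as a local parameter on $Y$ at $\infty_A$. Then $\cF\subset\Kb((z))$ and $\varphi z=z^q$. By \eqref{eq:ord} we have $\varphi u/u=cz+O(z^2)$, and Proposition \ref{prop:birational}(1) gives $c^{q-1}=1$. Replacing $z$ by $cz$, we may assume that $c=1$. We put $z=t^{q-1}$ and
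\[ U=t\prod_{i\geq0}\varphi^i\Big(\frac{zu}{\varphi u}\Big). \]
Then $\varphi U/U=\varphi u/u$. So $u\mapsto U$ defines a homomorphism $\cR\to\Kb((t))$ commuting with $\varphi$, which we write as $Q\mapsto\widetilde Q$.

Choose $\beta\in\Kb$ with $\beta^{q-1}=z(y_{A,0})$. For large $d$ the quotient $u(d)/U(\beta^{q^d})$ is a constant $\pi\in\mathbb C_\infty^\times$. Therefore
\begin{equation}\label{eq:pi}
Q(d)=\pi^s\widetilde Q(\beta^{q^d})\qquad\text{for $Q\in\cR^1_s$ and large $d$.}
\end{equation}
Taking $Q=\alpha_1$ shows that $\zeta_A(q-1)\in\Kb^\times\pi^{q-1}$.

For a word $\bb=([\eps_1]Q_1,\dots,[\eps_r]Q_r)$ in $\cB$, we put $\chi(\bb)=\eps_1\cdots\eps_r$ and
\[ \fL(\bb)=\sum_{d_1>\dots>d_r\geq0}\ \prod_i\eps_i^{d_i}\,\varphi^{d_i}\widetilde Q_i. \]
This power series converges near $0$, since each $\widetilde Q_i$ vanishes at $0$. If $\bb'$ is $\bb$ with its last letter removed, then
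\begin{equation}\label{eq:functional}
\chi(\bb)\,\varphi\fL(\bb)=\fL(\bb)-\widetilde Q_r\,\chi(\bb')\,\varphi\fL(\bb').
\end{equation}
The field $\cF(t)$ is finite over $\Kb(t)$ and stable under $\varphi$. So all $U^j\fL(\bb)$ with $j\geq0$ are Mahler series.

\begin{proposition}\label{prop:functional}
The series $U^j\fL(\bb)$, for $j\geq0$ and $\bb$ a word in $\cB$, are linearly independent over $\cF'$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first show that $U$ is transcendental over $\cF$. Otherwise, let its monic minimal polynomial have degree $n$ and constant term $a_0$. Applying $\varphi$ gives $\varphi a_0=(\varphi u/u)^na_0$. So $\varphi$ fixes $u^n/a_0$, contrary to \eqref{eq:eigen}.

\textbf{Step 2.} Let $s>0$, $\eps\in\mu$ and $f\in\cF'$ satisfy $\eps\varphi(fU^s)-fU^s\in\cF U^s$. We claim that $f\in\cF$.

We have $\varphi f=\eps^{-1}(u/\varphi u)^sf+f_0$ with $f_0\in\cF$. So $\varphi$ carries the minimal polynomial of $f$ over $\cF$ to that of $\varphi f$. This polynomial is separable, since $\Kb((t))/\cF$ is separable. Let $n$ be its degree and $\delta\neq0$ its discriminant. Then $\delta u^{sn(n-1)}$ is an eigenvector of $\varphi$, and \eqref{eq:eigen} forces $n=1$.

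\textbf{Step 3.} Suppose that $\sum a_\bb\fL(\bb)=0$ is a non-trivial relation over $\cF'(U)$. Choose it so that the largest depth $r$ is minimal, and then so that the number of terms of depth $r$ is minimal. Then $r\geq1$. We normalize $a_{\bb_0}=1$ for a word $\bb_0$ of depth $r$. Let $s$ and $\eps$ be the weight and the sign of its last letter.

Apply $\chi(\bb_0)\varphi$ to the relation, use \eqref{eq:functional}, and subtract the original relation. By minimality all coefficients of the result vanish.

In depth $r$ this gives $\chi(\bb_0)\varphi a_\bb=\chi(\bb)a_\bb$ in $\Kb((t))$. Hence $a_\bb\in\Kb$, and $a_\bb=0$ unless $\chi(\bb)=\chi(\bb_0)$. The coefficient of $\fL(\bb_0')$ then gives
\[ \eps\,\varphi a_{\bb_0'}-a_{\bb_0'}=\sum_{[\eps]Q\in\cB}a_{(\bb_0',[\eps]Q)}\,\widetilde Q. \]
We expand $a_{\bb_0'}$ in $\cF'((U))$ and compare the terms in $U^s$. By Step 2, a non-trivial $\Kb$-combination of $\cB_s$ equals $\Delta F$ for some $F\in[\eps]\cR_s$. Then $F\in\cE_s$ by definition, which contradicts the choice of $\cB_s$.
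\end{proof}

\subsection{Linear independence of the generators}

\begin{theorem}\label{thm:independence}
The numbers $\pi^j\Li(\bb)$, for $j\geq0$ and $\bb$ a word in $\cB$, are linearly independent over $\Kb$.
\end{theorem}

\begin{proof}
We split each sum according to the number of indices that are at least $d$. For large $d$, \eqref{eq:pi} gives
\[ \Li(\bb)=\sum_{\bb=\bb_1\bb_2}\chi(\bb_1)^d\,\pi^{w(\bb_1)}\,\fL(\bb_1)(\beta^{q^d})\,\Li_{<d}(\bb_2). \]
Here $\Li_{<d}(\bb_2)\in\Kb$ and $\pi^{-1}\in\Kb^\times U(\beta^{q^d})$. Substitute this in a non-trivial relation and divide by a large power of $\pi$. We obtain a $\Kb$-linear relation between the values at $\beta^{q^d}$ of a finite set of series $U^j\fL(\bb)$, and this set does not depend on $d$. The terms of largest depth show that the relation is non-trivial. This contradicts Proposition \ref{prop:functional} and Lemma \ref{lem:specialization}.
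\end{proof}

\section{Applications to Zagier-Hoffman's conjectures in arbitrary genus}\label{sec:applications}

\subsection{The finiteness theorem}

To count the letters we need elements of $\cE$ without common zero in $\cR^0$. The $\alpha_k$ do not suffice, even in genus zero. We produce further elements by solving $\Delta F\in\cA$ locally along Frobenius orbits.

\begin{proposition}\label{prop:parameters}
For every large $s$ divisible by $q$, there is $F\in\cE_s\cap\cR$ such that $\alpha_1$ and $F$ have no common zero in $\cR^0$.
\end{proposition}

\begin{proof}
As $\Kb$ is infinite, it suffices to treat one zero $y_0$ of $\alpha_1$ at a time. We know that $y_0$ is neither a point $\infty_\fa$ nor a point $y_{\fa,d}$ with $d>d_\fa$.

\medskip\noindent\textbf{Step 1: periodic orbits.} Let $y$ have period $n$ under $\varphi$, with $\nu(y)\neq\infty$. A basis of the fibre of $\cL$ at $y$ gives an evaluation map $\sigma_0$ on sections that are regular along the orbit. Put $\sigma_i=\sigma_0\circ\varphi^i$. Then $\sigma_i(u)\neq0$, and $\sigma_n=c^s\sigma_0$ in weight $s$ for some $c\in\Kb^\times$.

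For $i<j$, \eqref{eq:rec} gives $\sigma_j(e)=M\sigma_i(e)$, where $M$ is a polynomial of degree $j-i$ in $\tau$. Since $\sigma_n(e)=c^{-1}\sigma_0(e)c$, the series $\sigma_0(e)$ is not a polynomial.

For a root of unity $\rho$, let $\sigma_{i,\rho}:\cC\to\Kb$ be the homomorphism equal to $\rho^s\sigma_i$ in weight $s$. We claim that the $\sigma_{i,\rho}$ are pairwise distinct. For fixed $i$ they differ on $u$. If $\sigma_j=\sigma_{i,\rho}$ with $i<j$, then $\rho^{-1}\sigma_i(e)\rho=M\sigma_i(e)$. Iterating up to the order of $\rho$ gives $\sigma_i(e)=M'\sigma_i(e)$ with $\deg M'>0$, which is absurd. This proves the claim, and it shows that $c$ is not a root of unity.

It follows that, for $s>0$, $\Delta$ is bijective on the jets of $\cL^{\otimes s}$ of any fixed order along the orbit. Indeed, it is bijective on values because $c^s\neq1$, and it acts by $-1$ on the graded pieces of positive order.

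\medskip\noindent\textbf{Step 2: a construction.} Take $\gamma$ as in Proposition \ref{prop:birational}(3), and let $m\geq1$ be an integer bounding all $o^1_y(\gamma)$. Choose a finite set $\Sigma\subset Y(\Kb)$ containing $y_0$, the zeros of $\gamma$ and all $y_{\fa,d_\fa}$. We arrange that $\Sigma$ contains each periodic orbit that it meets, and meets each infinite orbit in a segment. Put $\Sigma'=\Sigma\cup\varphi(\Sigma)$.

Let $s$ be large. Let $Q\in(u\cC)_s$ satisfy $o^1_y(Q)\geq m$ at those $y\in\Sigma$ that are of the form $\infty_\fa$, or $y_{\fa,d}$ with $d\geq d_\fa$. We choose $F^y\in\cR_s$ with $o^0_y(F^y)\geq0$, for $y\in\Sigma'$, as follows.
\begin{itemize}
\item At the $\infty_\fa$, and at the $y_{\fa,d}$ with $d>d_\fa$, we put $F^y=0$.
\item On an infinite orbit, the remaining points of $\Sigma'$ form a segment. Its last point is either some $y_{\fa,d_\fa}$ or a point outside $\Sigma$. We choose $F^y$ freely at this last point, and go backwards by $F^y=\varphi F^{\varphi(y)}-Q$.
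\item On the remaining periodic orbits, we solve $\varphi F^{\varphi(y)}-F^y=Q$ to order $m$ by Step 1.
\end{itemize}
Then
\[ o^1_y(\varphi F^{\varphi(y)}-F^y-Q)\geq m\qquad\text{for all }y\in\Sigma. \]
At $y=y_{\fa,d_\fa}$ this holds because $o^1_y(F^y)\geq s/q$.

Since $\deg D^0>0$ and $s$ is large, the Riemann-Roch theorem provides $F\in\cR^0_s$ with $o^0_y(F-F^y)\geq m$ for all $y\in\Sigma'$. By \eqref{eq:o} we get $\Delta F-Q\in\gamma\cR^1\subset\cA$. Hence $F\in\cE_s$.

\medskip\noindent\textbf{Step 3: $y_0$ is not periodic.} Take $Q=0$. For $q\mid s$, the divisor $sD^0$ has integral coefficients at the last points of the segments. So we can choose $F^y$ with $o^0_y(F^y)=0$ there. By \eqref{eq:o} this property propagates backwards, and $F$ does not vanish at $y_0$.

\medskip\noindent\textbf{Step 4: $y_0$ is periodic.} We use the notation of Step 1 with $y=y_0$. The weights of the elements of $\cE\cap\cR$ not vanishing at $y_0$ form a semigroup. It suffices to show that no prime $\ell$ divides all of them.

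By Step 1 we have $\sigma_0(\alpha_k)\neq0$ for infinitely many $k$. In particular $\ell\neq p$. By Proposition \ref{prop:special}(2), we can choose such a $k$ for which $\alpha_k$ vanishes in $\cR^1$ at all $y_{\fa,d}\in\Sigma$ with $d\geq d_\fa$. Let $G$ be a high power of $u\alpha_k$. Step 2 applies to every $Q\in(G\cC)_s$ and gives $F\in\cE_s$ with
\[ (c^s-1)\sigma_0(F)=\sum_{0\leq i<n}\sigma_i(Q). \]
If $\ell$ divides all the weights in question, the right side vanishes whenever $s\equiv1\pmod\ell$. So
\[ \sum_{0\leq i<n}\ \sum_{\rho^\ell=1}\rho^{-1}\sigma_{i,\rho}(G)\,\sigma_{i,\rho}=0\qquad\text{on }\cC. \]
As $\sigma_0(G)\neq0$, this contradicts the linear independence of distinct characters.
\end{proof}

We write $\cA(x)$ and $\cE(x)$ for the Hilbert series of $\cA$ and $\cE$.

\begin{theorem}\label{thm:finite}
The algebra $\cE$ is finitely generated. The series
\[ (1-x)(1-x^{q-1})\cA(x)\qquad\text{and}\qquad(1-x^{q-1})(1-x^q)\cE(x) \]
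are polynomials. Further, $n_s=N\kappa s/q+O(1)$.
\end{theorem}

\begin{proof}
The space $\cA$ is a submodule of the finite $\Kb[u,\alpha_1]$-module $\cR^1[\mu]$. This gives the assertion on $\cA(x)$.

For $F$ and $s$ as in Proposition \ref{prop:parameters}, $\cE$ is a submodule of the finite $\Kb[\alpha_1,F]$-module $\cR^0[\mu]$. So $\cE$ is finitely generated, and $(1-x^{q-1})(1-x^s)\cE(x)$ is a polynomial. We apply this to both $s$ and $s+q$, and note that $1-x^s$ and $1-x^{s+q}$ have greatest common divisor $1-x^q$.

Finally, $\cA\supset\gamma\cR^1[\mu]$, so $\cR^1_s[\mu]/\cA_s$ has bounded dimension. The map $\Delta$ embeds $\cR^0_s[\mu]/\cE_s$ in this quotient. By \eqref{eq:ns},
\[ n_s=Ns(\deg D^1-\deg D^0)+O(1)=N\kappa s/q+O(1). \qedhere \]
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\subsubsection{Basis and dimensions}

Proposition \ref{prop:span} and Theorem \ref{thm:independence} give the basis and the direct sum in Theorem \ref{thm:B}. They also show that the sum in Proposition \ref{prop:span} is direct.

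By \eqref{eq:ns} we have $1-\sum n_sx^s=\cE(x)-\cA(x)$. So, by Theorem \ref{thm:finite}, formula \eqref{eq:P} defines a polynomial $P$. The estimate for $n_s$ gives
\[ P(1)=-(q-1)q\cdot N\kappa/q=-N(q-1)\kappa. \]
By Lemma \ref{lem:periods}, $R(x)=(1-x)\sum_j(\dim\Pi_j)x^j$ is a polynomial with non-negative coefficients, $R(0)=1$ and $R(1)=h$. Counting words gives the two generating series.

\subsubsection{Growth}

The $n_s$ are non-negative, and they are positive for large $s$. Hence $1-\sum n_sx^s$ has a unique zero $1/\lambda$ of least modulus, and this zero is simple and lies in $(0,1)$. This gives the asymptotic statement. The number $\lambda$ is an algebraic integer because $P(0)=1$.

By the definition of $\cA$ we have $\cA(x)\leq\frac{Nx}{1-x}\cE(x)$ coefficientwise. The two sides differ, since their poles at $1$ have orders $2$ and $3$. Evaluating at $x=1/(N+1)$ gives $\cA(x)<\cE(x)$, that is, $\sum n_sx^s<1$. So $\lambda<N+1$.

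\subsubsection{Computability}

The data of \S\ref{sec:geometry} are defined over a finite extension of $K$ and are obtained from Riemann-Roch spaces. Hence each $\cA_s$, $\cE_s$ and $\dim\Pi_j$ is computable. The polynomial $R$ is known once $\dim\Pi_j$ reaches $h$. To compute $P$ it suffices to find generators of $\cE$.

Let $\cE'$ be the algebra generated by the $\cE_s$ with $s\leq s_1$, where $s_1\geq q$, and put $\cA'=\sum_{j\geq1,\eps}[\eps]u^j\cE'$. Then $\Delta$ induces a map
\[ M^0=\cR^0[\mu]/\cE'\longrightarrow M^1=\cR^1[\mu]/\cA'. \]
By induction on the weight, $\cE'=\cE$ if and only if this map is injective in positive weights. This happens for large $s_1$, so we only have to decide it for a given $s_1$.

With Gr\"obner bases we first test two necessary conditions: $\cR^0[\mu]$ is finite over $\cE'$, and $M^0$, $M^1$ have bounded Hilbert functions. If they hold, we compute $G_0\in\cE'$ and $G_1\in\Kb[u,\alpha_1]$ of the same weight $m>0$, together with $s_2$, such that multiplication by $G_i$ is a bijection $M^i_s\to M^i_{s+m}$ for $s\geq s_2$. The weights below $s_2$ are checked directly.

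For $s_2\leq s<s_2+m$, choose representatives $F$ of a basis of $M^0_s$. Under these bijections, our map in weight $s+km$ becomes
\[ F\longmapsto(G_1^{-1}\varphi G_0)^k\,\varphi F-(G_1^{-1}G_0)^kF\in M^1_s. \]
Its minors are therefore linear recurrence sequences in $k$ over a global function field. By Derksen's theorem \cite{Der07}, the zero set of such a sequence is recognized by a computable finite automaton in base $p$. So we can decide whether the minors of size $\dim M^0_s$ have a common zero. This finishes the proofs. \qed

\subsection{Proof of Theorem \ref{thm:C}}

Take $F$ as in Proposition \ref{prop:parameters}. By \eqref{eq:o}, $\varphi\alpha_1$ and $\varphi F$ have no common zero in $\cR^1$. So $u$ is integral over $\varphi\cE$. For some $n$ we obtain rational elements $F_j\in\cE_j$ such that
\[ u(d)^n=\sum_{j=1}^nu(d)^{n-j}F_j(d+1)\qquad\text{for all }d\geq0. \]
By Lemma \ref{lem:bridge}, the sequence $F_j$ lies in $\cT_j$.

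Passing from strict to weak inequalities does not change the span of the truncated sums. So for $w\geq1$, the sequences $T(d+1)$ with $T\in\cT_w$ are spanned by the sums
\[ \sum_{i\leq d}\eps^iu(i)^sT'(i+1),\qquad s\geq1,\quad T'\in\cT_{w-s}. \]
If $s>n$, the relation above expresses such a sum through similar sums with smaller positive $s$. By induction on $w$, all exponents can be taken at most $n$. We let $d$ tend to infinity. \qed

\subsection{The case of genus zero}\label{sec:genus0}

For $A=\Fq[\theta]$ we have $Y=\mathbb P^1$, $D^1=\infty/(q-1)$ and $D^0=D^1-y_{A,0}/q$. Comparing dimensions gives $\cR^1=\Kb[u,\alpha_1]$. So $\cA_s=u\cR^1_{s-1}[\mu]$ consists of all sections in $\cR^1_s[\mu]$ that vanish at $\infty$. It has dimension $N\lceil s/(q-1)\rceil$.

The space $\cE_s$ is then spanned by the sections in $\cR^0_s[\mu]$ that vanish at $\infty$, together with $\alpha_1^{s/(q-1)}$ when $q-1\mid s$. Hence
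\[ n_s=N\lceil s/q\rceil-\begin{cases}1&\text{if }q-1\mid s,\\0&\text{otherwise.}\end{cases} \]
Formula \eqref{eq:P} gives $P(x)=1-N(x+\dots+x^{q-1})-x^q$, and $R=1$. This is the formula \eqref{eq:genus0} of \cite{IKLNDP,CCM23,IKLNDP2}.

\end{document}
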